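# A Toda theorem for the theory of the reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the entire real polynomial hierarchy lies in the third level of the counting hierarchy. The best previous bounds were level 9k+17 for sentences with k quantifier blocks, and level 4 for the existential theory of the reals. The new bound applies to every question about Nash equilibria that can be expressed with boundedly many real quantifier alternations. We also answer two questions of Berthelsen and Hansen about rational and irrational equilibria.

## 1. Introduction

Let $\Sigma_k\mathbb R$ be the class of languages that reduce in polynomial time to the truth of sentences over the ordered field $\mathbb R$ with $k$ quantifier blocks, the first existential. Thus $\Sigma_1\mathbb R=\exists\mathbb R$. The *real polynomial hierarchy* is $\mathsf{RPH}=\bigcup_k\Sigma_k\mathbb R$ [SS]. The *counting hierarchy* $\mathsf{CH}$ is the union of the levels $\mathsf C_0\mathsf P=\mathsf P$ and $\mathsf C_{j+1}\mathsf P=\mathsf{PP}^{\mathsf C_j\mathsf P}$.

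Berthelsen and Hansen [BH], continuing a long line of work, show that many decision problems about Nash equilibria are $\exists\mathbb R$-complete. Equilibrium refinements lead naturally to more quantifier blocks. To know how hard these problems are, one must locate the real classes among the classical ones.

**Previous results.** For over thirty years the best upper bound was $\mathsf{PSPACE}$ [Ca, R]. In 2026, Andrews, Garg and Schost [AGS] placed complex feasibility in $\mathsf{CH}$. OpenAI [O1] then proved $\exists\mathbb R\subseteq\mathsf C_{26}\mathsf P$ and $\Sigma_2\mathbb R\subseteq\mathsf{CH}$. The strongest bounds I know of are in Meiburg's paper [M]:
$$\exists\mathbb R\subseteq\mathsf{BPP}^{\mathsf C_3\mathsf P}\subseteq\mathsf C_4\mathsf P,\qquad \Sigma_k\mathbb R\subseteq\mathsf C_{9k+17}\mathsf P .$$

The second bound pays for each alternation with further levels of counting. For Boolean quantifiers, Toda's theorem $\mathsf{PH}\subseteq\mathsf P^{\mathsf{PP}}$ [To] shows that this is unnecessary. We show that it is unnecessary for real quantifiers too.

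**Theorem 1.** $\mathsf{RPH}\subseteq\mathsf{BPP}^{\mathsf C_2\mathsf P}\subseteq\mathsf C_3\mathsf P$.

The exponent of the running time depends on $k$, but the oracle does not. The bound is new even for $\exists\mathbb R$. It implies that $\mathsf{RPH}\ne\mathsf{CH}$ unless $\mathsf{CH}$ collapses. It uses only one more level of counting than Toda's bound for the subclass $\mathsf{PH}$. (The real analogue of Toda's theorem due to Basu and Zell [BZ] is a different statement, about real machines with an oracle for Betti numbers.)

**Method.** There are two main new steps.

1. *All quantifiers are made finite before any counting is done* (Sections 3–5). In deterministic polynomial time, we restrict them to real solutions of a single polynomial system with finitely many complex solutions.
2. *The finite sentence reduces to the sign of one integer* (Sections 6–8), which is an exponential sum of exponential products. The key observation is that a solution is real exactly when it has the same rank in two complex-conjugate orderings.

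Several tools come from earlier work. The sextic penalty in Section 5 appears in [M, O1]. From [M] we also take the use of Hensel lifting to make solutions simple, the evaluation of products along formal branches, and the use of approximate half-plane signs to label solutions. Lemma 8 is a variant of the sign algorithms of [ABKM, M]. We prove these tools in the forms we need, so Theorem 1 does not depend on any of the 2026 preprints.

## 2. Conventions and effective constants

Fix $k$. Polynomial bounds refer to the length of the input sentence and may depend on $k$. *Circuits* have gates $+,-,\times$ and constants $0,1$. Vectors carry the maximum norm, and $I=[-1,1]$.

A formula is *short* if it can be constructed in polynomial time and its number of quantifier blocks is bounded in terms of $k$. Its polynomials may be given by circuits, since quantified variables can name the gate values. As is standard, an existential formula $\varphi(x)$ can be rewritten in polynomial time as $\exists u\,F(x,u)=0$, where $F$ is a sum of squares of integer polynomials of degree at most 2.

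Put $\varepsilon_M=2^{-2^M}$. By repeated squaring, $1/\varepsilon_M$ has a circuit of size $O(M)$.

We use effective quantifier elimination [BPR, Theorem 14.16] in the following form. A short formula is equivalent to a quantifier-free formula whose integer polynomials have degrees and coefficient bit lengths less than $2^q$. Here $q$ is a polynomial in the length of the formula, depending only on the number of blocks. The proof of Theorem 1 uses only this bound and never performs the elimination.

**Lemma 1.** Let $\varphi$ be short, let $q$ be as above, and let $M>q$.

(a) If $\varphi(x)$ holds for all sufficiently large $x\in\mathbb R$, it holds for all $x\ge1/\varepsilon_M$. If it holds for all sufficiently small $x>0$, it holds on $(0,\varepsilon_M]$. If it defines a finite set, the nonzero elements have absolute value in $[\varepsilon_M,1/\varepsilon_M]$.

(b) If $\varphi$ defines a subset of $\mathbb R^n$ with empty interior, it fails at $(\varepsilon_M,\varepsilon_{2M},\dots,\varepsilon_{nM})$.

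(c) Fix a real vector $x$. Suppose that for each large $R$, the formula $\varphi(x,R,T)$ holds for all large $T$. Then $\varphi(x,R,R^{2^M})$ holds for all large $R$.

*Proof.* Consider the nonzero polynomials of the quantifier-free formula. Part (a) follows from Cauchy's bounds on their roots.

For (b), substitute $\tau^{2^{(i-1)M}}$ for the $i$th variable. Distinct monomials stay distinct, so each polynomial becomes a nonzero polynomial in $\tau$ with the same coefficients. By Cauchy's bound it does not vanish at $\tau=\varepsilon_M$. Thus $\varphi$ has constant truth value near the given point, and that value must be false.

For (c), fix $x$ and discard the polynomials that become identically zero. The roots in $T$ of the others are $O(R^{2^q})$ as $R\to\infty$. Beyond these roots the truth value does not depend on $T$. ∎

## 3. From sentences to compact games

A *minimax expression* is a function
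$$V(x)=\operatorname*{opt}_{y_1\in I^n}\cdots\operatorname*{opt}_{y_m\in I^n}f(x,y_1,\dots,y_m),$$
where each opt is max or min and $f$ is a circuit. It is continuous and semialgebraic. For bounded $m$, its graph has a short definition.

Schaefer and Štefankovič [SS] show that real quantifiers can be bounded without adding alternations. We can afford extra alternations, which permits a short proof.

**Lemma 2.** From a sentence with $k$ blocks one can construct, in polynomial time, a minimax expression with no free variables and $m=2k+2$ moves. Its value is at least $3$ if the sentence is true, and at most $-3$ otherwise.

*Proof.* Say that a minimax expression $V(x,R)$ *represents* a set $X$ if
$$x\in X\iff V(x,R)\ge0\text{ for all large }R.$$
By semialgebraicity, $x\notin X$ then implies $V(x,R)<0$ for all large $R$.

The zero set of $F$ is represented by $-F^2$. Our sentence is obtained from a zero set by $k+1$ projections and at most $2k$ complementations, so it suffices to handle these two operations.

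*Complement.* Use $-R^{2^M}V(x,R)-1$. This is a minimax expression, with max and min exchanged. If $x\in X$, it is eventually negative. If $x\notin X$, it is eventually nonnegative by Lemma 1(c), applied to $T\cdot V(x,R)\le-1$.

*Projection.* Let $V(x,y,R)$ represent $X$. Put
$$U(x,R,T)=\max_{y\in I^n}\ \min_{s\in I}\ V\bigl(x,\,Ry,\,R+s^2(T-R)\bigr).$$
For $T\ge R$, the last argument ranges over $[R,T]$. If some $(x,y)$ lies in $X$, then $U(x,R,T)\ge0$ for all large $R$ and all $T\ge R$.

Otherwise, fix $R>0$. The open sets $\{y:V(x,Ry,R')<0\}$, for $R'\ge R$, cover $I^n$. Finitely many of them suffice, so $U(x,R,T)<0$ for all large $T$. By Lemma 1(c), $U(x,R,R^{2^M})$ represents the projection of $X$.

Each operation increases the size polynomially, and each projection adds two moves. Dummy variables make all blocks the same size. We end with an expression $V(R)$. By Lemma 1(a), for suitable $M$ the sentence is true exactly when $v=V(1/\varepsilon_M)\ge0$. By Lemma 1(a) again, $v<0$ implies $v\le-\varepsilon_{M'}$ for a polynomially bounded $M'$. Finally, replace the circuit $f$ by $6f/\varepsilon_{M'}+3$. ∎

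## 4. Finite sets of moves

Let $f(x_1,\dots,x_m)$ be the payoff of the game from Lemma 2. Let $V_j(x_1,\dots,x_j)$ be the value after $j$ moves, so that $V_m=f$ and $V_0$ is the value of the game.

**Theorem 2.** In polynomial time one can construct existential formulas defining nonempty finite sets $S_1,\dots,S_m\subseteq I^n$ with the following property. Restricting move $j$ to $S_j$, for every $j$, changes the value of the game by at most $1$.

The idea is that optimality needs alternating quantifiers, while stationarity does not. After a small generic perturbation, only finitely many moves are stationary.

For a Lipschitz function $W$, the *Clarke subdifferential* $\partial W(x)$ is the convex hull of all limits of $\nabla W(x_\nu)$, where $x_\nu\to x$ through points of differentiability. We use two standard facts [Cl, Chapter 2]:

- **(C1)** The graph of $\partial W$ is closed.
- **(C2)** If $\psi$ is differentiable at $x$ and $W-\psi$ has a local maximum or minimum at $x$, then $\nabla\psi(x)\in\partial W(x)$.

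Say that a smooth function $G(x,u)$ *generates* $W(x)$ if, for every $x$ and every $p\in\partial W(x)$, some $u$ satisfies
$$G(x,u)=W(x),\qquad \nabla_xG(x,u)=p,\qquad \nabla_uG(x,u)=0 .$$
A smooth Lipschitz function generates itself. The next lemma uses Carathéodory's theorem in the manner of nonsmooth Sard theorems [BDDR].

**Lemma 3.** Let $W(x,y)$ be Lipschitz and generated by $G(x,y,u)$. Let $V(x)=\operatorname{opt}_{y\in\mathbb R^n}W(x,y)$, and suppose the optimum is always attained in one fixed compact set $Y$. Then, for every $d\ge\dim x$, the function $V$ is generated by
$$G'=\sum_{i=0}^d\omega_i\,G(x,y_i,u_i),\qquad \omega_0=1-\omega_1-\dots-\omega_d .$$
The auxiliary variables are $\omega_1,\dots,\omega_d$ and all the $y_i,u_i$. They are unconstrained.

*Proof.* The function $V$ is Lipschitz. Let $N(x)$ be the set of $p$ such that $(p,0)\in\partial W(x,y)$ for some $y\in Y$ with $W(x,y)=V(x)$. By (C1) and compactness, $N$ has closed graph.

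Suppose $V$ is differentiable at $x$, and let $y\in Y$ be optimal. The function $(x',y')\mapsto W(x',y')-V(x')$ has a global extremum at $(x,y)$. So $\nabla V(x)\in N(x)$ by (C2). Taking limits and convex hulls gives $\partial V(x)\subseteq\operatorname{conv}N(x)$ for every $x$.

Given $p\in\partial V(x)$, Carathéodory's theorem gives a convex combination $p=\sum_{i=0}^d\omega_ip_i$ with $p_i\in N(x)$. Since $G$ generates $W$, there are $y_i,u_i$ such that, at $(x,y_i,u_i)$,
$$G=V(x),\qquad\nabla_xG=p_i,\qquad\nabla_yG=0,\qquad\nabla_uG=0.$$
At this point $G'=V(x)$ and $\nabla_xG'=p$, and the derivatives in $y_i$ and $u_i$ vanish. The derivative in $\omega_i$ is $G(x,y_i,u_i)-G(x,y_0,u_0)=0$. ∎

The following lemma is a relative of the generic finiteness results of [DL].

**Lemma 4.** Let $G:\mathbb R^e\to\mathbb R$ and $\xi:\mathbb R^e\to\mathbb R^n$ be smooth and semialgebraic. For all $c\in\mathbb R^n$ outside a semialgebraic set of dimension less than $n$, the set
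$$\{\xi(w):\nabla_w(G+c\cdot\xi)(w)=0\}$$
is finite.

*Proof.* We use basic semialgebraic dimension theory [BCR]. Partition $\{(c,w):\nabla_w(G+c\cdot\xi)=0\}$ into finitely many smooth semialgebraic manifolds. On each of them,
$$d(G+c\cdot\xi)=\sum_i\xi_i\,dc_i,\qquad\text{and hence}\qquad\sum_i d\xi_i\wedge dc_i=0 .$$
So the map $(c,w)\mapsto(c,\xi(w))$ sends every tangent space to an isotropic subspace of the symplectic space $\mathbb R^{2n}$. Its rank is therefore at most $n$, and its image has dimension at most $n$.

An infinite semialgebraic set has positive dimension. If the image had infinite fibres over an $n$-dimensional set of $c$, its dimension would be at least $n+1$. ∎

*Proof of Theorem 2.* Let $\sigma(t)=2t/(1+t^2)$, applied coordinatewise. It is smooth and Lipschitz, and it maps both $\mathbb R^n$ and $I^n$ onto $I^n$.

Fix $j$ and treat the history $a=(x_1,\dots,x_{j-1})$ as a parameter. Start from $f(a,\sigma(t_j),\dots,\sigma(t_m))$ and apply Lemma 3 to $t_m,\dots,t_{j+1}$ in turn, with $d=mn$. This gives a smooth rational function $G_j(a;t,u)$ that generates $t\mapsto V_j(a,\sigma(t))$ for every $a$. It is built from at most $(mn+1)^m$ copies of $f$, so it has polynomial size. Define
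$$T_j(a,c)=\bigl\{\sigma(t):\ \exists u\ \ \nabla_{t,u}\bigl(G_j(a;t,u)+c\cdot\sigma(t)\bigr)=0\bigr\}.$$
This set has a short existential definition with parameters $a,c$. To obtain it, differentiate gate by gate and introduce variables for the reciprocals $1/(1+t^2)$.

Let $x=\sigma(t)$ optimize $V_j(a,x)+c\cdot x$ over $I^n$, in the direction of move $j$. By (C2), $-\nabla(c\cdot\sigma)(t)$ is a Clarke subgradient of $V_j(a,\sigma(\cdot))$ at $t$. The generating property gives $x\in T_j(a,c)$. Hence $T_j(a,c)$ contains a move that is optimal for $V_j(a,\cdot)$ up to an error of $2n|c|$.

Suppose $S_1,\dots,S_{j-1}$ have been constructed. Let $S_j(c)$ be the union of the sets $T_j(a,c)$ over $a\in S_1\times\dots\times S_{j-1}$. It has a short existential definition. There are finitely many $a$, so by Lemma 4 the set of $c$ for which $S_j(c)$ is infinite has empty interior. That set of $c$ has a short definition, because a bounded set is infinite exactly when it contains arbitrarily close pairs of distinct points.

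By Lemma 1(b), $S_j(c)$ is finite for $c=(\varepsilon_M,\dots,\varepsilon_{nM})$ and a polynomially bounded $M$. Take $M$ large enough that also $2n|c|\le1/m$, and put $S_j=S_j(c)$. The formula size grows polynomially at each of the constantly many steps.

For every history in $S_1\times\dots\times S_{j-1}$, the set $S_j\subseteq I^n$ contains a move that is optimal up to $1/m$. By backward induction, the restricted and unrestricted values after $j$ restricted moves differ by at most $(m-j)/m$. ∎

## 5. One polynomial system

Write $S=S_1\times\dots\times S_m$ as $\pi(F^{-1}(0))$. Here $F\ge0$ is an integer polynomial of degree at most 4 on $\mathbb R^r$, and $\pi=(\pi_1,\dots,\pi_m)$ is a coordinate projection. Scale $F$ so that its coefficients are divisible by $24^2$.

Let $P(X)=X(X^2-1)(X^2-4)$ and $D=5^r$. Consider the system
$$P(z_i)+t\,\partial_iF(z)=0\qquad(i=1,\dots,r).\tag{1}$$
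For real $t$, its real solutions are the critical points of
$$\Psi_t=\Phi+12tF,\qquad\text{where }\ \Phi(z)=\sum_i\bigl(2z_i^6-15z_i^4+24z_i^2\bigr).$$

**Lemma 5.** For $t\in5\mathbb Z$, system (1) has exactly $D$ distinct complex solutions. Their coordinates are algebraic integers of absolute value $O(1+|t|^{1/2})$, where the constant depends on $F$.

*Proof.* The equations express each $z_i^5$ by terms of degree at most 3. So the quotient of $\mathbb Z[z]$ by (1) is spanned over $\mathbb Z$ by the $D$ monomials with all exponents at most 4. This gives integrality, and shows that there are at most $D$ solutions.

Modulo 5 the system is $P(z_i)=0$. It has $D$ solutions, each with invertible Jacobian. Hensel's lemma lifts them to $D$ distinct 5-adic solutions. These are algebraic, so there are also $D$ complex solutions.

Finally, the equation for a coordinate of largest modulus gives $|z|^5=O((1+|t|)|z|^3)$ when $|z|\ge1$. ∎

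**Lemma 6.** In polynomial time one can construct circuits for an integer $K\in5\mathbb Z$ and for polynomials $h,g$ with the following properties. Let $\mathcal Z\subset\mathbb C^r$ be the solution set of (1) at $t=K$, and let
$$C=\{\alpha\in\mathcal Z\cap\mathbb R^r:h(\alpha)>0\}.$$
Then $h$ has no zero on $\mathcal Z$, $g$ has no zero on $\mathcal Z^m$, and the input sentence is equivalent to
$$Q_1\alpha_1\in C\ \cdots\ Q_m\alpha_m\in C:\quad g(\alpha_1,\dots,\alpha_m)>0.\tag{2}$$
Here $Q_j$ is $\exists$ for a maximizing move and $\forall$ for a minimizing move.

*Proof.* By Lemma 1(a), choose $R=1/\varepsilon_M$ so that every $y\in S$ is the projection of a zero $z^y$ of $F$ with $\Phi(z^y)<R-1$. Let $C_t$ be the set of real solutions of (1) with $\Psi_t<R-\frac12$. We claim that $\pi(C_t)\to S$ in Hausdorff distance as $t\to\infty$.

Let $\delta>0$ be less than half of every distance between distinct points of $S$. The function $\Phi$ is bounded below and tends to infinity with $|z|$. So for $t\ge1$ the sets $\{\Psi_t<R\}$ lie in one compact set, and $F=O(1/t)$ on them. For large $t$, their projections therefore lie within $\delta/2$ of $S$. In particular, so does $\pi(C_t)$.

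Conversely, for $y\in S$, minimize $\Psi_t$ over the closed set $\{z:|\pi z-y|\le\delta\}$. The minimum is attained and is at most $\Psi_t(z^y)<R-1$. For large $t$, a minimizer thus projects to within $\delta/2$ of a point of $S$, and that point must be $y$. The minimizer is then an interior point, so it is critical and lies in $C_t$. This proves the claim.

By Lemma 1(a), choose $\delta=\varepsilon_{M'}$ so that moving a point of $I^{mn}$ by at most $\delta$ changes $f$ by at most 1. By the claim and Lemma 1(a), choose $K=5^{2^{M''}}$ so that $\pi(C_K)$ is within Hausdorff distance $\delta$ of $S$. All these conditions have short definitions, so $M,M',M''$ are polynomially bounded. Put
$$h=2(R-\Psi_K)-1,\qquad g(\alpha_1,\dots,\alpha_m)=2f(\pi_1\alpha_1,\dots,\pi_m\alpha_m)+1 .$$
Then $C=C_K$. Neither polynomial vanishes at solutions, because $1/2$ is not an algebraic integer.

Each $\pi_j(C)$ is within Hausdorff distance $\delta$ of $S_j$. By Lemma 2 and Theorem 2, the game with payoff $f$ and move sets $\pi_j(C)$ has value at least $1$ if the sentence is true, and at most $-1$ otherwise. This gives (2). ∎

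## 6. Sums of products and their signs

A family of integer polynomials $E_w(Z)$, indexed by strings $w$, is a **ΣΠ family** if
$$E_w(Z)=\sum_{u\in\{0,1\}^s}\ [Y^{e(w,u)}]\prod_{v\in\{0,1\}^s}\Gamma_{w,u,v}(Y,Z).\tag{3}$$
Here:

- $s$ is a polynomial in $|w|$, and $Y=(Y_1,\dots,Y_s)$;
- $[Y^e]$ extracts the coefficient of the monomial $Y^e$;
- the binary exponent vector $e(w,u)$ and the circuit $\Gamma_{w,u,v}$ are computable in polynomial time.

There may be exponentially many variables $Z$, each named by a string. Degrees and coefficient bit lengths are at most $2^{\operatorname{poly}(|w|)}$. If there are no variables $Z$, we speak of **ΣΠ integers**.

**Lemma 7.** ΣΠ families are closed under the following operations, applied uniformly:

1. sums of exponentially many members;
2. products of polynomially many members;
3. extraction of a coefficient in one variable;
4. substitution of polynomial-time computable circuits for the variables.

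*Proof.* For a sum, append the summation index to $u$. For a product, concatenate the indices $u$, use disjoint sets of variables $Y$, and let $v$ range over all the factors. For a coefficient, move the variable into $Y$. For a substitution, substitute into each $\Gamma$. Index ranges can be padded with summands 0 and factors 1. ∎

We also allow the constant $i=\sqrt{-1}$ in circuits. The result is then $E'+iE''$, where $E'$ and $E''$ are ΣΠ families over $\mathbb Z$. Indeed, replace $i$ by a variable $T$, and take $E'=\sum_j(-1)^j[T^{2j}]E$ and $E''=\sum_j(-1)^j[T^{2j+1}]E$.

**Lemma 8.** The sign of a ΣΠ integer $X=X_w$ can be computed in randomized polynomial time with a $\mathsf C_2\mathsf P$ oracle, with error probability at most $1/100$.

*Proof.* We use two operations.

*Products.* Modulo a prime $p$ of polynomial length, a product of exponentially many polynomial-time computable residues $a_v$ is computable in $\mathsf{FP}^{\mathsf{PP}}$. With an $\mathsf{NP}$ oracle, test for a zero factor, factor $p-1$, and find a generator $\gamma$ of $\mathbb F_p^*$. If no factor is zero, count the triples $(v,j,j')$ with $\gamma^j=a_v$ and $0\le j'<j\le p-2$. This count is the sum of the discrete logarithms, so it determines the product.

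*Sums.* A sum of exponentially many nonnegative $\mathsf{FP}^{\mathsf{PP}}$ values lies in $\#\mathsf P^{\mathsf{PP}}$. Our machine can therefore compute it exactly.

Choose a sufficiently large $N=2^{\operatorname{poly}(|w|)}$ such that $|X|\le2^N$ and $N$ bounds all degrees and exponents in (3). For a prime $p>N+1$, orthogonality of characters gives
$$X\equiv\sum_u\sum_{y\in(\mathbb F_p^*)^s}a_{p,u,y}\pmod p,\qquad a_{p,u,y}=(-1)^s\,y^{-e(w,u)}\prod_v\Gamma_{w,u,v}(y).\tag{4}$$
Each residue $a_{p,u,y}$ is computable in $\mathsf{FP}^{\mathsf{PP}}$.

For an integer $x\in[N+1,N^3]$, let $\Pi_x$ be the product of the primes in $(N+1,x]$. By Chebyshev's estimates, $\Pi_{N^3}>4\cdot2^N$. For each prime $p$ dividing $\Pi_x$, let $c_{p,u,y}\in\{0,\dots,p-1\}$ be the residue of $a_{p,u,y}(\Pi_x/p)^{-1}$. It too is computable in $\mathsf{FP}^{\mathsf{PP}}$. Put
$$\tau_x=\sum_{p,u,y}c_{p,u,y}/p .$$
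By the Chinese remainder theorem, $\Pi_x\tau_x$ is an integer congruent to $X$ modulo $\Pi_x$.

Round each term to polynomially many bits and sum. This computes a number $\tilde\tau_x$ within $1/(8N^3)$ of $\tau_x$. Define
$$n_x=\lfloor\tilde\tau_x+\tfrac12\rfloor,\qquad X_x=\Pi_x(\tau_x-n_x).$$
Then $X_x\equiv X\pmod{\Pi_x}$ and $|X_x|\le\frac58\Pi_x$. Consequently,
$$|X|<\Pi_x/4\ \Longrightarrow\ X_x=X.\tag{5}$$

We can test whether $X_x=X$ by comparing them modulo a random prime in $(N^3,N^{10}]$. The residue of $X$ comes from (4). The residue of $X_x=\sum c_{p,u,y}\,\Pi_x/p-n_x\Pi_x$ comes from the same two operations. A nonzero difference has at most $N^4$ prime factors, so one test errs with probability at most $1/N$.

Since $X_{N+1}=0$, one test decides whether $X=0$. Otherwise $X_{N+1}\ne X$, while $X_{N^3}=X$ by (5). Bisection, maintaining these two conditions at the endpoints, finds in $O(\log N)$ tests an $x$ with $X_{x-1}\ne X$ and $X_x=X$. By (5),
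$$|\tau_x-n_x|=\frac{|X|}{\Pi_x}\ge\frac{\Pi_{x-1}}{4\Pi_x}\ge\frac1{4N^3}.$$
So $\tilde\tau_x-n_x$ has the sign of $X$. ∎

## 7. Symmetric functions of the solutions

Introduce a vector $Z_b$ of $r$ variables for each of the $D$ indices $b\in\{-2,\dots,2\}^r$. If a polynomial $E((Z_b)_b)$ is invariant under all permutations of these vectors, its value $E(\mathcal Z)$ at the $D$ solutions is well defined. From now on, the index of a family includes $F$ and the circuit for $K$.

**Lemma 9.** If $E$ is a ΣΠ family of such symmetric polynomials, then $E(\mathcal Z)$ is a family of ΣΠ integers.

*Proof. Formal solutions.* Fix $b$. Substitute $z=b+24y$ in (1), and divide equation $i$ by $24P'(b_i)$. The number $P'(b_i)\in\{4,-6,24\}$ divides 24, and $24^2$ divides $F$. So the result is a system $H(y,t)=0$ with integer coefficients. It satisfies $H(0,0)=0$, and its Jacobian $H'$ in $y$ is the identity at $(0,0)$.

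Starting from $y_0=0$ and $B_0=\mathrm{Id}$, run Newton's iteration over $\mathbb Z[t]$:
$$y_{j+1}=y_j-B_jH(y_j,t),\qquad B_{j+1}=B_j\bigl(2\,\mathrm{Id}-H'(y_{j+1},t)B_j\bigr).$$
By induction, $H(y_j,t)\equiv0$ and $H'(y_j,t)B_j\equiv\mathrm{Id}$ modulo $t^{2^j}$. Thus (1) has a solution $z_b(t)\in\mathbb Z[[t]]^r$ with $z_b(0)=b$. Modulo $t^{2^j}$ it agrees with $z_b^{(j)}=b+24y_j$. A circuit for $z_b^{(j)}$ can be constructed in time polynomial in $j$ and the size of $F$.

*The value is a polynomial in $t$.* The quotient of $\mathbb Q[t,z]$ by (1) is spanned over $\mathbb Q[t]$ by the $D$ monomials used in Lemma 5. They form a basis, since the system has $D$ distinct solutions over $\mathbb Q((t))$. So multiplication by a monomial $z^a$ has a trace in $\mathbb Q[t]$.

Whenever $t$ is specialized in a field over which (1) has $D$ distinct solutions, the algebra splits into $D$ copies of that field. The trace then equals the sum of $z^a$ over the solutions. In characteristic zero, every symmetric polynomial in the vectors $Z_b$ is a polynomial in the power sums $\sum_bZ_b^a$. Hence there is a single polynomial $e\in\mathbb Q[t]$ such that
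$$e(t)=E((z_b(t))_b),$$
and such that, for every $t_0\in5\mathbb Z$, the number $e(t_0)$ is the value of $E$ at the complex solutions for $t=t_0$.

*Evaluation.* Let $\Delta=2^{\operatorname{poly}}$ bound the degree of $E$. The growth bound in Lemma 5 gives $\deg e\le\Delta$. Choose a polynomially bounded $j$ with $2^j>\Delta$. Then
$$E(\mathcal Z)=e(K)=\sum_{l=0}^{\Delta}K^l\,[t^l]\,E\bigl((z_b^{(j)}(t))_b\bigr).$$
This is a ΣΠ integer by Lemma 7. ∎

## 8. Proof of Theorem 1

We need a small circuit that approximates the indicator of a half-plane. Write $\mathbf 1[\cdot]$ for an indicator, and put
$$\Omega_M=\{x\in\mathbb C:\ \varepsilon_M\le|x|\le1/\varepsilon_M,\ \ |\operatorname{Re}x|\ge2^{-M}|x|\}.$$

**Lemma 10.** In time polynomial in $M$ one can construct circuits $\theta_0,\theta_1\in\mathbb Z[x]$ such that, on $\Omega_M$, we have $\theta_0\ne0$ and $\theta=\theta_1/\theta_0$ is within $2^{-M}$ of $\mathbf 1[\operatorname{Re}x>0]$.

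*Proof.* We use the classical scaled Newton iteration for the sign. Let $\gamma=2^{-M}$ and $J(x)=(x+1/x)/2$. Since $J$ is odd, it suffices to follow a point with $\operatorname{Re}x>0$. The sector $\{x\neq0:\operatorname{Re}x\ge\gamma|x|\}$ is convex and closed under inversion, so $J$ preserves it. On this sector,
$$\gamma\le|J(x)|\le\max(|x|,1/|x|).$$

Put $x_M=x$ and $x_{j-1}=\varepsilon_{j-1}J(x_j)$. Since $\varepsilon_j=\varepsilon_{j-1}^2$, induction gives $\gamma\varepsilon_j\le|x_j|\le1/(\gamma\varepsilon_j)$. In particular, $\gamma/2\le|x_0|\le2/\gamma$. For $\zeta=(x_0-1)/(x_0+1)$ we get
$$1-|\zeta|^2=\frac{4\operatorname{Re}x_0}{|x_0+1|^2}\ge\frac{\gamma^2}2 .$$

Each further application of $J$ squares $\zeta$. After $3M+4$ applications we reach a point $x_*$ with $|\zeta_*|\le\exp(-2^{M+2})$. Then $\theta=(1+x_*)/2=1/(1-\zeta_*)$ is within $2^{-M}$ of 1. By oddness, $\theta$ is within $2^{-M}$ of 0 on the opposite sector.

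Carry numerators and denominators separately. None vanishes, since every iterate is finite and nonzero. ∎

We now reduce (2) to the sign of one ΣΠ integer.

### Step 1. Order the solutions and recognize the real ones

Let $L$ be the least power of two with $L\ge300D^m$. Choose $\lambda\in\mathbb Z[i]^r$ and $\mu\in\mathbb Z[i]$ with all real and imaginary parts independent and uniform in $\{1,\dots,L\}$. Write $\lambda\cdot d=\sum_j\lambda_jd_j$.

Fix a nonzero $d\in\mathbb C^r$, and let $\|d\|$ be the largest absolute value of a real or imaginary part of a coordinate. We always have $|\lambda\cdot d|\le2rL\|d\|$. The quantity $\operatorname{Re}(\lambda\cdot d)$ is a linear form in the random integers, and one of its coefficients is $\pm\|d\|$. Conditioning on the other integers shows that
$$|\operatorname{Re}(\lambda\cdot d)|\ge\|d\|/2\quad\text{with probability at least }1-1/L.$$
The same argument applies to $\mu$ times a nonzero scalar.

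Apply this to the differences $\alpha-\beta$ of distinct solutions, and to the values of $h$ on $\mathcal Z$ and of $g$ on $\mathcal Z^m$. There are at most $3D^m$ of these, and all are nonzero. Their norms form a finite set with a short definition, so Lemma 1(a) bounds them above and below. Hence there is a polynomially bounded $M_0$ such that, with probability at least $0.99$, all the numbers
$$\lambda\cdot(\alpha-\beta),\qquad\bar\lambda\cdot(\alpha-\beta),\qquad\mu h(\alpha),\qquad\mu g(\alpha_1,\dots,\alpha_m)$$
lie in $\Omega_M$ for every $M\ge M_0$. The assertion for $\bar\lambda$ follows from that for $\lambda$, because $\mathcal Z$ is closed under conjugation. Assume this event from now on.

For $\nu\in\{\lambda,\bar\lambda\}$, define
$$\operatorname{rk}_\nu(\alpha)=\#\{\beta\in\mathcal Z:\operatorname{Re}(\nu\cdot\beta)<\operatorname{Re}(\nu\cdot\alpha)\}.$$
This is a bijection from $\mathcal Z$ to $\{0,\dots,D-1\}$. Conjugation gives $\operatorname{rk}_{\bar\lambda}(\alpha)=\operatorname{rk}_\lambda(\bar\alpha)$. Therefore
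$$\alpha\text{ is real}\iff\operatorname{rk}_\lambda(\alpha)=\operatorname{rk}_{\bar\lambda}(\alpha).\tag{6}$$

Put $\chi_\ell(\alpha)=\mathbf 1[\operatorname{rk}_\lambda(\alpha)=\ell]\cdot\mathbf 1[\operatorname{rk}_{\bar\lambda}(\alpha)=\ell]$. Define two tables of bits, with sums over all complex solutions:
$$A(\ell)=\sum_\alpha\chi_\ell(\alpha)\,\mathbf 1[\operatorname{Re}(\mu h(\alpha))>0],$$
$$B(\ell_1,\dots,\ell_m)=\sum_{\alpha_1,\dots,\alpha_m}\mathbf 1[\operatorname{Re}(\mu g(\alpha_1,\dots,\alpha_m))>0]\ \prod_{j=1}^m\chi_{\ell_j}(\alpha_j).$$
By (6) and $\operatorname{Re}\mu>0$, we have $A(\ell)=1$ exactly when the solution of $\lambda$-rank $\ell$ lies in $C$. On tuples of such ranks, $B$ records whether $g>0$.

### Step 2. Replace the quantifiers by a polynomial

Put $T_m=B$, and define
$$T_{j-1}(\vec\ell\,)=\begin{cases}\bigvee_\ell A(\ell)\,T_j(\vec\ell,\ell)&\text{if }Q_j=\exists,\\[2pt] 1-\bigvee_\ell A(\ell)\,\bigl(1-T_j(\vec\ell,\ell)\bigr)&\text{if }Q_j=\forall.\end{cases}$$
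Then $T_0$ is the truth value of (2).

We use the probabilistic polynomials of [BRS, Ta]. The Valiant–Vazirani lemma [VV] gives an efficiently sampled random set $H\subseteq\{0,\dots,D-1\}$, with a polynomial-time membership test, that meets any fixed nonempty set in exactly one point with probability $\Omega(1/\log D)$. Take independent samples $H_1,\dots,H_N$, and replace every disjunction $\bigvee_\ell x_\ell$ by
$$1-\prod_{a=1}^N\Bigl(1-\sum_{\ell\in H_a}x_\ell\Bigr).\tag{7}$$
On bits, this is correct if all $x_\ell$ are 0, or if some $H_a$ contains exactly one $\ell$ with $x_\ell=1$. There are at most $D^m$ disjunctions. So for a polynomially bounded $N$, with probability at least $0.99$, all replacements are correct on their true inputs. Assume this event too.

We obtain an integer polynomial $\mathcal T$ in the table entries with $\mathcal T(A,B)=T_0$. Because $m$ is constant, $\mathcal T$ has polynomial degree, and the absolute values of its coefficients sum to at most $2^{\operatorname{poly}}$. Hence, for some $\eta=2^{-\operatorname{poly}}$, changing each entry by a complex number of modulus at most $\eta$ changes the value by at most $1/4$.

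### Step 3. Approximate the tables

In the definitions of $A$ and $B$, replace $\mathbf 1[\operatorname{Re}x>0]$ by $\theta(x)$ from Lemma 10. Replace $\mathbf 1[\operatorname{rk}_\nu(\alpha)=\ell]$ by
$$\rho_{\nu,\ell}(\alpha)=[Y^\ell]\prod_{\beta\ne\alpha}\bigl(1+(Y-1)\,\theta(\nu\cdot(\alpha-\beta))\bigr).$$
Call the resulting tables $\tilde A$ and $\tilde B$.

With exact indicators in place of $\theta$, this product would be $Y^{\operatorname{rk}_\nu(\alpha)}$. The coefficients of each factor have total error at most $2^{1-M}$. So, if $2^M\ge4D$, the error in $\rho_{\nu,\ell}$ is at most $(1+2^{1-M})^D-1\le4D2^{-M}$. Each table entry thus has error $O(D^{m+1}2^{-M})$. Choose a polynomially bounded $M\ge M_0$ that makes this at most $\eta$. Then
$$|\mathcal T(\tilde A,\tilde B)-T_0|\le1/4.\tag{8}$$

### Step 4. Clear denominators

Put
$$W_\nu=\prod_{(\alpha,\beta):\,\alpha\ne\beta}\theta_0(\nu\cdot(\alpha-\beta)),\qquad W_h=\prod_\alpha\theta_0(\mu h(\alpha)),\qquad W_g=\prod_{\vec\alpha\in\mathcal Z^m}\theta_0(\mu g(\vec\alpha)),$$
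and let $W=(W_\lambda W_{\bar\lambda})^mW_hW_g$. By Lemma 10, $W\ne0$. We have
$$W_\nu\,\rho_{\nu,\ell}(\alpha)=[Y^\ell]\prod_{(\alpha',\beta):\,\alpha'\ne\beta}\Bigl(\theta_0(\nu\cdot(\alpha'-\beta))+\mathbf 1[\alpha'=\alpha]\,(Y-1)\,\theta_1(\nu\cdot(\alpha'-\beta))\Bigr).$$
This is a coefficient of a single product of small circuits. Likewise, $W_h\theta(\mu h(\alpha))$ and $W_g\theta(\mu g(\vec\alpha))$ are single products, in which one factor $\theta_0$ is replaced by $\theta_1$.

In these expressions, replace the solutions by the variable vectors $Z_b$. Read the conditions $\alpha'=\alpha$ and $\alpha'\ne\beta$ as conditions on the indices $b$. Include the ranks and all random choices in the index of the family. By Lemma 7, the expressions for
$$W,\qquad W\tilde A(\ell),\qquad W\tilde B(\vec\ell\,)$$
are then ΣΠ families over $\mathbb Z[i]$. They are symmetric, because permuting the indices $b$ only permutes summands and factors. Apply Lemma 9 to their parts $E'$ and $E''$. It shows that the real and imaginary parts of the three displayed numbers are ΣΠ integers.

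Let $\tilde T_j$ be the values of the recursion in Step 2, computed from $\tilde A,\tilde B$ using (7). Put $d_m=1$ and $d_{j-1}=N(d_j+1)$. These numbers are polynomially bounded. For an existential step,
$$W^{d_{j-1}}\tilde T_{j-1}(\vec\ell\,)=W^{d_{j-1}}-\prod_{a=1}^N\Bigl(W^{d_j+1}-\sum_{\ell\in H_a}\bigl(W\tilde A(\ell)\bigr)\bigl(W^{d_j}\tilde T_j(\vec\ell,\ell)\bigr)\Bigr).$$
A universal step is the same after replacing each $\tilde T$ by $1-\tilde T$. Each of the $m$ steps uses only exponential sums and polynomially long products. By Lemma 7, the real and imaginary parts of $U=W^{d_0}\mathcal T(\tilde A,\tilde B)$ are ΣΠ integers. Hence so is
$$X=4|U|^2-|W^{d_0}|^2 .$$

By (8), $X>0$ if the sentence is true and $X<0$ if it is false. Lemma 8 finds the sign of $X$. The total error probability is at most $0.03$, so $\Sigma_k\mathbb R\subseteq\mathsf{BPP}^{\mathsf C_2\mathsf P}$ for every $k$. Finally, $\mathsf{BPP}^{\mathsf C_2\mathsf P}\subseteq\mathsf{PP}^{\mathsf C_2\mathsf P}=\mathsf C_3\mathsf P$. ∎

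## 9. Nash equilibria

Games are given in strategic form with rational payoffs. Theorem 1 places all the $\exists\mathbb R$-complete problems of [BH] in $\mathsf{BPP}^{\mathsf C_2\mathsf P}$. The same bound holds for the existence of an equilibrium with any property that has a short definition.

For example, an equilibrium is *essential* if every sufficiently close game has an equilibrium close to it. The direct definition of its existence has the five blocks $\exists x\,\forall\epsilon\,\exists\delta\,\forall G'\,\exists x'$. For this sentence the previous general bound gives level 62, and Theorem 1 gives level 3.

Two problems in [BH] are not first-order over $\mathbb R$. They ask whether some equilibrium has an irrational probability, and whether some equilibrium has only rational probabilities. Berthelsen and Hansen leave open whether the first is decidable. They also ask whether the second is hard for $\exists\mathbb Q$, the class defined by the existential theory of the rationals. Both questions have short answers, independent of Theorem 1.

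**Theorem 3.**

(a) Existence of an irrational Nash equilibrium is decidable in exponential time.

(b) Existence of a rational Nash equilibrium is $\exists\mathbb Q$-complete, even for three-player zero-sum games.

*Proof.* (a) The set of all probabilities that occur in equilibria is an existentially definable subset of $[0,1]$. Quantifier elimination [BPR] describes it by univariate polynomials in exponential time. If it contains an interval of positive length, answer yes. Otherwise it consists of finitely many roots of these polynomials. These roots can be isolated and tested for rationality in time polynomial in the size of the description.

(b) Membership is immediate. Rational solvability of systems of quadratic equations is $\exists\mathbb Q$-complete. By [BH, Theorem 9], it reduces to our problem for three-player zero-sum games under a promise: if a rational solution exists, then one exists in the Euclidean unit ball. We show how to enforce this promise.

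Given a quadratic system in $x$, homogenize it with a new variable $x_0$. Add two more variables $y,z$ and the equation
$$8z^2=1+x_0y .$$
Since $1/8$ is not a rational square, every rational solution has $x_0\ne0$. Then $x/x_0$ solves the original system.

Conversely, a rational solution of the original system gives a rational solution $(x_0,x)$ of the homogeneous system with $x_0\ne0$. Scale it to have Euclidean norm at most $1/2$. Choose a rational $z$ so close to $1/\sqrt8$ that $y=(8z^2-1)/x_0$ satisfies $|y|\le1/2$. Then $z^2<1/2$, so $(x_0,x,y,z)$ is a rational solution in the unit ball. ∎

The preprint [O2, Theorem 1.1] states that no algorithm decides whether an integer polynomial has a rational zero. Granting that result, Theorem 3(b) shows that it is undecidable whether a three-player zero-sum game has a rational Nash equilibrium.
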